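\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\ff{\mathbb{F}_2}
\def\zh{\zz[\tfrac12]}
\def\nn{\mathscr{N}}
\def\mm{\mathscr{M}}
\def\ww{\mathcal{W}}
\def\uL{\underline{L}}
\def\id{\operatorname{id}}
\def\ad{\operatorname{ad}}

\begin{document}

\title{Symplectic instanton homology at two and away from two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the symplectic instanton homology $HSI(Y)$ that Manolescu and Woodward associate to a closed three-manifold. With coefficients in $\zz/2\zz$, we show that it is isomorphic to framed instanton homology, as a relatively $\zz/4\zz$-graded vector space. After inverting $2$, we show that it is determined by the first homology, linking form and triple cup products of $Y$; for a rational homology sphere it is free of rank $|H_1(Y;\zz)|$. This proves the variant of the Atiyah-Floer Conjecture stated by Manolescu and Woodward, and gives a negative answer to their question about Heegaard Floer homology.
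\end{abstract}

\maketitle

\section{Introduction}

The Atiyah-Floer Conjecture \cite{Atiyah} predicts that the instanton homology \cite{Floer} of a three-manifold $Y$ can be recovered from a Heegaard splitting, by Lagrangian Floer theory in the $SU(2)$-character variety of the splitting surface. That variety is singular, so one has to replace it by something smooth. Two replacements are relevant here.

Manolescu and Woodward \cite{MW} use the extended moduli space. They obtain a relatively $\zz/8\zz$-graded abelian group $HSI(Y)$, and their main theorem is that it is a topological invariant. Cazassus \cite{Caz1, Caz2} defined twisted groups $HSI(Y,c)$ for $c\in H_1(Y;\ff)$, proved a K\"unneth formula and a surgery exact triangle, and constructed cobordism maps. He also computed the groups for certain plumbings and branched double covers. To our knowledge, no comparison of $HSI$ with a gauge-theoretic invariant has been proved.

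Wehrheim and Woodward \cite{WWField} instead add a torus to the surface and use a nontrivial $SO(3)$-bundle. This gives a relatively $\zz/4\zz$-graded group $SI^\#(Y)$. Daemi, Fukaya and Lipyanskiy \cite{DFL} proved that it is isomorphic to the framed instanton homology $I^\#(Y)$ of Kronheimer and Mrowka \cite{KM}; see \cite{Wuebben} for compatibility with cobordisms. The relation between $SI^\#$ and $HSI$ was left open in \cite[Section 7.3]{MW}.

The purpose of this paper is to identify the invariant $HSI$. The answer at the prime $2$ is very different from the answer at the other primes. All closed three-manifolds below are connected and oriented.

\begin{theorem}\label{thm:two}
For every closed three-manifold $Y$, there are isomorphisms of relatively $\zz/4\zz$-graded vector spaces
$$HSI(Y;\ff)\cong SI^\#(Y;\ff)\cong I^\#(Y;\ff).$$
\end{theorem}

The first isomorphism is the new one. The second is \cite[Theorem 3]{DFL}, whose grading conventions for $I^\#$ we adopt.

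\begin{theorem}\label{thm:odd}
Let $Y$ be a closed three-manifold and $c\in H_1(Y;\ff)$.

(a) If $c\cdot F$ is odd for some closed oriented surface $F\subset Y$, then $HSI(Y,c)\otimes\zh=0$.

(b) If $b_1(Y)=0$, then $HSI(Y,c)\otimes\zh$ is free of rank $|H_1(Y;\zz)|$.

(c) For any $Y$, the relatively graded module $HSI(Y)\otimes\zh$ depends only on $H_1(Y;\zz)$, the linking form on its torsion, and the triple cup product forms on $H^1(Y;\zz/n\zz)$ for $n\geq 0$.
\end{theorem}

Manolescu and Woodward conjectured that $HSI(Y)\otimes\qq$ agrees with the group $\widetilde{HF}(Y)$ defined by Donaldson in \cite[Section 7.3.3]{Donaldson}. A theorem of Fr{\o}yshov \cite{Froyshov} implies that the latter is always one-dimensional. Thus Theorem~\ref{thm:odd} settles \cite[Conjecture 1.2]{MW}:

\begin{corollary}\label{cor:conj}
For every integral homology sphere $Y$, the relatively $\zz/8\zz$-graded vector spaces $HSI(Y)\otimes\qq$ and $\widetilde{HF}(Y)$ are isomorphic. Both have dimension one.
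\end{corollary}

For a homology sphere, then, all the interesting information in $HSI$ is $2$-primary torsion. It also follows that the rank of $HSI$ can differ from that of Heegaard Floer homology, which answers \cite[Question 7.5]{MW}, and that the first isomorphism in Theorem~\ref{thm:two} fails over $\qq$. We do not determine the orders of the $2$-primary summands; see Section~\ref{sec:comparisons}.

Let us outline the proofs. For Theorem~\ref{thm:odd}, we first treat the torus bundle with monodromy $-I$. It lies in an exact triangle with two copies of the quaternionic space form, and a Klein four-group acts on all three terms. When $2$ is invertible, the decomposition into characters forces the Floer homology of the bundle to vanish. Identity elements and the exact triangle then propagate the vanishing to all pairs in (a). Parts (b) and (c) follow by surgery. The reduction to surface bundles is modeled on familiar arguments in instanton theory, and the use of the Cochran-Gerges-Orr theorem in (c) follows Lidman's treatment of $HF^\infty$ in \cite{Lidman}.

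For Theorem~\ref{thm:two}, we write down a string of Lagrangian correspondences whose Floer homology can be computed in two ways, as $HSI(Y;\ff)\otimes E$ and as $SI^\#(Y;\ff)\otimes E$. Here $E$ is nonzero and does not depend on $Y$. To cancel $E$ without losing the grading, we keep track of the action filtration.

\section{Floer homology}

\subsection{The semipositive, quilted case}\label{sec:quilt}

We work in the framework of \cite[Sections 2.3 and 6.2]{MW}; see also \cite[Section 2]{Caz1}. Each manifold $M$ is compact, and has a symplectic form $\omega$ and a closed two-form $\tilde\omega$ with $[\tilde\omega]=c_1(TM)/4$. The form $\tilde\omega$ degenerates along a hypersurface $R$, possibly empty. It agrees with $\omega$ on an open set $\ww$, where all perturbations are supported. The minimal Chern number of $M\setminus R$ is even.

Lagrangian correspondences are simply connected, compatible with the hypersurfaces, and spin away from them. Every nonconstant holomorphic sphere or disk of zero $\tilde\omega$-area is required to have intersection number with the hypersurfaces equal to a negative multiple of $2$.

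We write strings of correspondences, and compositions, from left to right, and denote transposes by a superscript $t$. Let $\uL$ be a string from a point to a point whose generalized intersection points lie in the sets $\ww$. Counting quilted strips disjoint from the hypersurfaces defines a complex $CF(\uL)$ over $\zz$ \cite[Theorem 6.5]{MW}. It is relatively $\zz/N\zz$-graded, with differential of degree $-1$. Here $N=8$ if all the minimal Chern numbers are multiples of $4$, and $N=4$ otherwise. If the string passes through a point, its complex is the tensor product of the complexes of the two halves.

Let $A(u)$ be the $\tilde\omega$-area of a quilted strip $u$, including the Hamiltonian term. It is nonnegative for Floer trajectories. By monotonicity \cite[Lemma 2.8]{MW}, there is a real function $r$ on the generators, unique up to a constant, such that a strip from $x$ to $y$ has index
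\begin{equation}\label{eq:index}
I(u)=8A(u)+r(x)-r(y).
\end{equation}

\begin{theorem}[{\cite[Theorem 6.7]{MW}}]\label{thm:compose}
Suppose that two adjacent correspondences in $\uL$ have an embedded composition, which again satisfies the conditions above. Suppose that every nonconstant holomorphic quilted cylinder of zero area with seams on these three correspondences has intersection number a negative multiple of $2$. Then replacing the pair by its composition does not change $HF(\uL)$.
\end{theorem}

The isomorphisms, in both directions, count the $Y$-maps of Lekili and Lipyanskiy \cite{LL}. We call two strings \emph{equivalent}, and write $\sim$, if they are related by a sequence of such replacements and their inverses.

A holomorphic patch of zero area is either constant or contained in $R$. Hence the conditions on disks and cylinders hold automatically if each patch has $R=\emptyset$ or borders a seam that is disjoint from the hypersurfaces.

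\subsection{Identity elements}

\begin{lemma}\label{lem:unit}
Let $\uL$ be a string from a point to $M$, and $\uL'$ a string from $M$ to a point. Assume that $(\uL,\uL^t)$ and $(\uL,\uL')$ are as in Section~\ref{sec:quilt}, with $N=8$. If $k$ is a field and $HF(\uL,\uL^t;k)=0$, then $HF(\uL,\uL';k)=0$.
\end{lemma}

\begin{proof}
In the monotone case, Wehrheim and Woodward \cite{WWFunctor} define a product
$$HF(\uL,\uL^t)\otimes HF(\uL,\uL')\to HF(\uL,\uL')$$
and an element of $HF(\uL,\uL^t)$ that acts as the identity; the signs are treated in \cite{WWOrient}. The lemma follows from this. The construction uses moduli spaces of quilts of dimension at most one, over a fixed domain or a one-parameter family of domains. In our setting we count only quilts disjoint from the hypersurfaces, and we have to check regularity and compactness.

Every patch has an end converging to a point of $\ww$. Therefore perturbations supported in $\ww$ achieve regularity. As in the proof of \cite[Theorem 6.5]{MW}, they also make the quilts in spaces of dimension at most one transverse to the hypersurfaces.

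The compactness argument in that proof is local on the domain. Consider a Gromov limit. A bubble of positive area would leave principal components of negative expected dimension, so all bubbles have zero area. Each of them contributes at most $-2$ to the intersection number with the hypersurfaces. Each intersection point of a principal component is transverse and contributes at most $1$. Such a point must carry a bubble, since otherwise it would persist in the approximating quilts. The total intersection number is zero, so there are neither bubbles nor intersection points. Thus the only degenerations are the usual breakings.
\end{proof}

\subsection{Clean intersections}

We recall the Morse-Bott spectral sequence of Po\'zniak \cite{Pozniak}; see \cite{Schmaschke} for orientations. It is used for $HSI$ in \cite[Section 7.2]{MW}.

\begin{lemma}\label{lem:MB}
Suppose that the generalized intersection of $\uL$ is clean, with components $Q_a$ of dimension at most three. Then there is a spectral sequence, with differentials of degree $-1$, from
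$$\bigoplus_a H_{*-d_a}(Q_a;o_a\otimes k)$$
to $HF_*(\uL;k)$. The shifts $d_a\in\zz/N\zz$ and the rank one integral local systems $o_a$ do not depend on the field $k$. If $N=8$, no differential connects two classes from the same component.
\end{lemma}

To obtain it, one perturbs by a small Morse function on $\bigcup Q_a$ and filters the periodic $\zz$-graded complex by action. The trajectories of small area give the Morse differential with coefficients in $o_a$. The last assertion follows from \eqref{eq:index}: two classes from $Q_a$ in adjacent degrees lie at the same action level. If the data are invariant under a finite group, the spectral sequence is equivariant.

\subsection{The action filtration}\label{sec:action}

In this subsection we use coefficients in $\ff$ and reduce the gradings modulo $4$. The filtration we need is in the spirit of \cite{FS}.

Fix regular data with Hamiltonian perturbation $H$. Let $F_\rho CF_j$ be the span of the generators $x$ of degree $j$ with $r(x)\geq\rho$. Let $F_\rho HF_j$ consist of the classes that have a representative in $F_\rho CF_j$. If $m(j,\rho)$ is the jump of $\dim F_\rho HF_j$ at $\rho$, set
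$$P_H=\sum_{j,\rho} m(j,\rho)\,t^j s^\rho\in\zz[\zz/4\zz\times\rr].$$

We can normalize the gradings and the functions $r$ for all $H$ at once, so that \eqref{eq:index} also holds for continuation strips. The continuation map from $H$ to $H'$ counts strips of index zero, and these have $A\geq-\|H-H'\|$ for a suitable $C^0$ norm. It therefore takes $F_\rho$ into $F_{\rho-8\|H-H'\|}$, and so does its inverse. It follows that the exponents in $P_H$ converge as $H\to0$.

We denote the limit by $P(\uL)$. It is well defined up to multiplication by a monomial, and we write $\doteq$ for equality up to monomials. Setting $s=1$ gives the Poincar\'e polynomial of $HF(\uL;\ff)$.

\begin{lemma}\label{lem:P}
(a) If $\uL\sim\uL'$, then $P(\uL)\doteq P(\uL')$.

(b) If $\uL$ and $\uL'$ both go from a point to a point, then $P(\uL,\uL')\doteq P(\uL)P(\uL')$.

(c) If the generalized intersection of $\uL$ is clean and diffeomorphic to $SO(3)$, then $P(\uL)$ is nonzero and is not a zero divisor.
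\end{lemma}

\begin{proof}
(a) Consider one embedded composition. Choose a small $H$ that makes the composed string transverse, and do not perturb on the manifold being removed. The two strings then have the same generators, with the same gradings and the same function $r$. The $Y$-maps have the same monotonicity constant as strips, and a constant $Y$-map has index and area zero. So $Y$-maps satisfy \eqref{eq:index} as well. Those of index zero have $A\geq0$, and hence $r(y)\geq r(x)$. Thus the isomorphisms in both directions preserve the filtrations, and the two elements $P_H$ agree. Now let $H\to0$.

(b) In each $CF_j$, choose a basis adapted both to the filtration and to the flag consisting of the boundaries and the cycles. This splits $CF$, as a filtered complex, into a part with zero differential and an acyclic part. The first part is $HF$ with its filtration. Tensoring two such splittings gives a splitting of the same kind.

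(c) Perturb by a small Morse function with four critical points $x_0,\dots,x_3$. We can normalize so that $x_j$ has degree $j$, and $r(x_j)\to j$ as the perturbation shrinks. By \eqref{eq:index}, an index one trajectory from $x_j$ to $x_{j-1}$ has small area. These trajectories are counted by the Morse differential of $SO(3)$, which is zero modulo $2$. The only other possible term of the differential goes from $x_0$ to $x_3$. Hence
$$P(\uL)\doteq ts+t^2s^2\qquad\text{or}\qquad P(\uL)\doteq1+ts+t^2s^2+t^3s^3.$$
In both cases, the coefficient of the highest power of $s$ is a unit in $\zz[\zz/4\zz]$.
\end{proof}

\section{Moduli spaces}

\subsection{Notation}

Let $G=SU(2)$, viewed as the group of unit quaternions. For $h\geq 1$, define
$$\mu:G^{2h}\to G,\qquad \mu(A_1,B_1,\dots,A_h,B_h)=\prod_{i=1}^h[A_i,B_i].$$
This is a submersion away from $\mu^{-1}(I)$.

We write $\nn_h$ for the cut extended moduli space of a genus $h$ surface with one boundary component \cite[Section 4.5]{MW}. It satisfies the hypotheses of Section~\ref{sec:quilt}, with
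$$\nn_h\setminus R=\{\mu\neq-I\},\qquad \mu^{-1}(I)\subset\ww.$$
The minimal Chern number of $\nn_h\setminus R$ is a multiple of $4$.

A genus $h$ handlebody gives a Lagrangian $L\cong G^h$ in $\mu^{-1}(I)$, invariant under conjugation. For a Heegaard splitting of $Y$ with Lagrangians $L_0$ and $L_1$, we have $HSI(Y)=HF(L_0,L_1^t)$.

\subsection{The odd moduli space}\label{sec:oddmod}

For $b\geq1$, set
$$Z_b=\mu^{-1}(-I)\subset G^{2b},\qquad \mm_b=Z_b/SO(3),$$
where the conjugation action is free. The space $Z_1$ is a single orbit, so $\mm_1$ is a point. For $b\geq2$, the manifold $\mm_b$ with its Atiyah-Bott form is compact, simply connected and monotone. It has minimal Chern number $2$ and the same monotonicity constant as $\nn_h$; see \cite{WWField}. So it fits into Section~\ref{sec:quilt}, with $R=\emptyset$.

For a handlebody Lagrangian $L\subset G^{2h}$, put
$$\bar L=\{[y,l]\mid y\in Z_1,\ l\in L\}\subset\mm_{1+h}.$$
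By definition, $SI^\#(Y)=HF(\bar L_0,\bar L_1^t)$; compare \cite[Section 7.3]{MW}.

\begin{lemma}\label{lem:C}
For $b\geq2$, the set
$$C_b=\{([x],[y];(x,y))\mid x\in Z_2,\ y\in Z_b\}\subset(\mm_2\times\mm_b)^-\times\nn_{2+b}$$
is a simply connected Lagrangian correspondence, disjoint from the hypersurface.
\end{lemma}

\begin{proof}
We have $\mu(x,y)=I$, so $C_b\cong Z_2\times Z_b$ avoids $R$. It has half the ambient dimension.

Cut the surface into a pair of pants and two pieces of genus $2$ and $b$. On the pair of pants, all the connections in $C_b$ have the same central holonomy. Hence tangent vectors to $C_b$ can be represented by twisted one-forms that vanish there. The integral defining the symplectic form then splits into the two Atiyah-Bott integrals. Thus $C_b$ is Lagrangian.

The map $\mu$ is a proper submersion over the contractible set $G\setminus\{I\}$. So $Z_b$ is homotopy equivalent to $G^{2b}\setminus\mu^{-1}(I)$. The real algebraic set $\mu^{-1}(I)$ has codimension three at irreducible points, and its reducible part has dimension $2b+2\leq6b-3$. Hence $Z_b$ is simply connected.
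\end{proof}

\section{Symplectic instanton homology}

\subsection{Twisted groups}\label{sec:twisted}

Let $W$ be a connected cobordism between connected surfaces with one boundary component, with vertical boundary an annulus, and let $c\in H_1(W;\ff)$. Cazassus decomposes $W$ into elementary pieces and obtains a string $\uL(W,c)$ between the spaces $\nn_h$. Up to equivalence, it does not depend on the decomposition \cite[Theorem 3.22]{Caz1}. When $W$ is a closed manifold $Y$ with a ball removed, the Floer homology of the string is $HSI(Y,c)$.

Represent $c$ by a link. The generalized intersection points are the representations into $G$ of the group of the link complement that send meridians to $-I$. At such a representation $\rho$, the intersection of the tangent spaces is the space of cocycles $Z^1(Y;\ad\rho)$. In particular, an orbit with $H^1(Y;\ad\rho)=0$ is a clean component.

If $b_1(Y)=0$, the Euler characteristic of $HSI(Y,c)$ is $\pm|H_1(Y;\zz)|$. For $c=0$ this is in \cite[Section 7.1]{MW}. Twisting translates a Lagrangian by a central element of $G^{2h}$, and this does not change intersection numbers.

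\begin{theorem}[{Cazassus \cite[Theorems 1.1 and 1.3]{Caz1}}]\label{thm:caz}
(a) The group $HSI(Y\#Y',c+c')$ is given by the K\"unneth formula. Over a field, it is the tensor product of the groups of the summands.

(b) Let $X$ be a compact oriented three-manifold with torus boundary, and $c\in H_1(X;\ff)$. Let $\alpha,\beta,\gamma$ be slopes with $\alpha\cdot\beta=\beta\cdot\gamma=\gamma\cdot\alpha=-1$. If $k_\alpha$ is the core of the Dehn filling $X(\alpha)$, there is an exact triangle
$$\cdots\to HSI(X(\alpha),c+k_\alpha)\to HSI(X(\beta),c)\to HSI(X(\gamma),c)\to\cdots.$$
\end{theorem}

Any three slopes at pairwise distance one can be oriented and ordered as in (b), with whichever one we like in the role of $\alpha$.

We also need the form of the proof of (b). The three groups are the Floer homologies of $\uL(X,c)$ with three Lagrangian spheres in $\nn_1$. Two of the maps, which we call the \emph{counted maps}, come from counts of index zero quilts: triangles for one, and sections of a Lefschetz fibration for the other. Together with a null-homotopy of their composite, they identify one complex with a mapping cone, up to quasi-isomorphism. Consequently the triangle holds with any coefficients, and its maps are homogeneous for the relative $\zz/8\zz$-gradings.

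\subsection{Central symmetries}\label{sec:sym}

Let $X$ be as in Theorem~\ref{thm:caz}(b), and choose $\uL(X,c)$ from a Heegaard splitting of $X$. The group $H^1(X;\ff)=\operatorname{Hom}(\pi_1X,\{\pm I\})$ acts on each manifold in the string, by multiplying holonomies. The action preserves the two-forms, the hypersurfaces and the correspondences; compare the action in \cite{Caz2}.

Away from the hypersurfaces, each correspondence is an open subset of a power of $G$, on which the action is by central translations. These preserve the left-invariant framing, so the action lifts to the spin structures. Therefore, for a slope $\delta$, the subgroup of classes vanishing on $\delta$ acts on the Floer homology of the filling $X(\delta)$, twisted along its core or not. This is a genuine linear action with any coefficients. Each element shifts the relative grading by a constant, which is $0$ or $4$.

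The action commutes with conjugation and preserves the moment map, so the base almost complex structures of \cite[Proposition 4.12]{MW} can be chosen invariant. It is also free on the open part of the moduli space of the Heegaard surface, and hence on the product of the sets $\ww$. So there are invariant regular perturbations, and the spectral sequence of Lemma~\ref{lem:MB} is equivariant.

\begin{lemma}\label{lem:equiv}
The group $\Gamma=\ker\bigl(H^1(X;\ff)\to H^1(\partial X;\ff)\bigr)$ acts on all three terms of the exact triangle, and commutes with the two counted maps.
\end{lemma}

\begin{proof}
An element of $\Gamma$ is the identity on $\nn_1$. So it preserves the three Lagrangian spheres and the Lefschetz fibration, as well as $\uL(X,c)$ and the spin structures. It carries the oriented moduli spaces defining a counted map, for one choice of auxiliary data, to those for another choice. By the usual continuation argument, the induced maps on homology do not depend on the data.
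\end{proof}

\section{Coefficients away from two}

Throughout this section, $k$ is a field of characteristic different from $2$.

\subsection{The quaternionic space form}

Let $X_n$ be the Seifert space over the disk with $n$ exceptional fibers of type $(2,1)$, with either orientation. Then
$$\pi_1X_n=\langle q_1,\dots,q_n,f\mid f\text{ central},\ q_i^2f=1\rangle.$$
The boundary torus has basis $q=q_1\cdots q_n$ and $f$. Write $X_n(a,b)$ for the filling along $q^af^b$. From the presentation we read off the following facts.
\begin{itemize}
\item $X_2(1,0)$ is a lens space with fundamental group $\zz/4\zz$.
\item $X_2(1,1)=S^1\times S^2$. The core of the filling is homologous to $\pm f$, so it is zero modulo $2$.
\item $X_2(2,1)$, $X_3(1,1)$ and $X_3(1,2)$ have fundamental group the quaternion group $Q_8$. (For the last one, use the generators $q_if$.) Thus each is $S^3/Q_8$, up to orientation.
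\end{itemize}

The space $\operatorname{Hom}(Q_8,G)$ consists of four central points and one free orbit $SO(3)$. It is clean, because the group is finite.

\begin{lemma}\label{lem:Q8}
With either orientation, $\dim HSI(S^3/Q_8;k)=4$.
\end{lemma}

\begin{proof}
Write $U=HSI(S^3/Q_8;k)$. The group $H^1(S^3/Q_8;\ff)$ preserves the free orbit and permutes the central points transitively. Hence the four points have the same degree, say $0$. Let $x\in\zz/8\zz$ be the shift of the free orbit.

The homology of $SO(3)$ with a rank one local system over $k$ is either zero, or $k$ in degrees $0$ and $3$. Since $U$ has Euler characteristic $\pm4$, Lemma~\ref{lem:MB} shows that $\dim U$ is $4$ or $6$. Suppose that it is $6$. Then $U$ has a basis in degrees
$$0,\ 0,\ 0,\ 0,\ x,\ x+3.$$

Apply Theorem~\ref{thm:caz}(b) to $X_2$, with $c=0$, the slopes $(1,1),(1,0),(2,1)$, and $\alpha=(1,1)$. All three groups are untwisted. The representation space of the lens space consists of two points and a two-sphere, and the Euler characteristic is $\pm4$. So its Floer homology has four generators of the same parity, two of which differ in degree by $2$. The representation space of $S^1\times S^2$ is $S^3$. So its Floer homology has two generators, which differ in degree by $3$. These descriptions hold over every field. In particular,
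\begin{equation}\label{eq:six}
\dim HSI(S^3/Q_8;\ff)\leq6.
\end{equation}

Since $\dim U=4+2$, the map between the other two terms vanishes over $k$. So the degrees of $U$ are obtained by translating and combining the two lists just described. Let $e$ be the even member of $\{x,x+3\}$ and $o$ the odd one. The four degrees from the lens space must be even, and two of them differ by $2$. Therefore $e=\pm2$, and $e$ is one of these four. The remaining degrees, $0$ and $o$, come from $S^1\times S^2$, so $o=\pm3$. As $e-o=\pm3$, this leaves $(e,o)=(2,5)$ or $(6,3)$. Thus $x=2$ or $x=3$.

Now use Lemma~\ref{lem:MB} over $\ff$. The free orbit contributes four classes, in degrees between $2$ and $6$. None of these is adjacent to degree $0$, so there are no differentials. The homology has dimension $8$, which contradicts \eqref{eq:six}.
\end{proof}

\subsection{A torus bundle}

The manifold $X_3$ fibers over the circle. The fiber is a double cover of the disk branched at three points, that is, a once-punctured torus. Its boundary has slope $\alpha=q^2f^3$. Hence $X_3(2,3)$ is a torus bundle, and the core $k_\alpha$ meets the fiber once.

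\begin{proposition}\label{prop:torus}
We have $HSI(X_3(2,3),k_\alpha;k)=0$.
\end{proposition}

\begin{proof}
Denote this vector space by $V$. The group $H^1(X_3;\ff)\cong\{\pm1\}^3$ acts on representations by changing the signs of $q_1,q_2,q_3$. All its elements vanish on $\alpha$, so it acts on $V$. The subgroup $\Gamma$ of Lemma~\ref{lem:equiv} consists of the triples with product $1$. Let $\sigma=(-1,1,1)$.

\smallskip
\emph{Step 1: the generators.} Let $\rho:\pi_1X_3\to G$ satisfy $\rho(\alpha)=-I$. Since $\alpha$ is null-homologous, $\rho$ is not abelian, so $\rho(f)=\pm I$. If $\rho(f)=I$, all the $\rho(q_i)$ are central, which is impossible. Therefore $\rho(f)=-I$, the $\rho(q_i)$ are imaginary quaternions, and $\rho(q)=\pm I$. It follows that $(\rho(q_1),\rho(q_2),\rho(q_3))$ is conjugate to $(\mathbf i,\mathbf j,\pm\mathbf k)$. We obtain two free orbits $Q_\pm\cong SO(3)$.

On the torus fiber, $\ad\rho$ is a flat $SO(3)$-bundle with $w_2\neq0$. It is thus a sum of three nontrivial characters, and has no cohomology. By the Wang sequence, $H^1(X_3(2,3);\ad\rho)=0$. So the orbits are clean.

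The element $\sigma$ exchanges $Q_+$ and $Q_-$. The elements of $\Gamma$ act on $(\mathbf i,\mathbf j,\pm\mathbf k)$ as conjugation by $1,\mathbf i,\mathbf j,\mathbf k$. So they act on each orbit by translations of $SO(3)$.

\smallskip
\emph{Step 2: $\dim V$ is $0$ or $4$, and $\Gamma$ acts on $V$ through a single character.} Apply Lemma~\ref{lem:MB}. If the local systems are nontrivial, then $V=0$. Otherwise the spectral sequence starts with four classes, in degrees
$$x,\quad x+3,\quad x+\delta,\quad x+3+\delta,$$
where $\delta\in\{0,4\}$ is the degree of $\sigma$. If $\delta=0$, there are no differentials and $\dim V=4$. If $\delta=4$, the even part of $V$ has even dimension. Since the Euler characteristic is zero, $\dim V$ is again $0$ or $4$.

Translations are isotopic to the identity. So an element of $\Gamma$ acts on all of $H_*(Q_+;k)$ by one sign, coming from the local system. It acts on $H_*(Q_-;k)$ by the same sign, because it commutes with $\sigma$.

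\smallskip
\emph{Step 3: the other two terms.} Let $U$ be the Floer homology of $X_3(1,1)$ or $X_3(1,2)$. The group $\Gamma$ permutes the four central representations simply transitively. So the spectral sequence for $U$ starts with the regular representation of $\Gamma$, plus a summand of dimension $0$ or $2$ from the free orbit. As in Step 2, $\Gamma$ acts on this summand through a single character. Every character of $\Gamma$ therefore has odd multiplicity in $U$. By Lemma~\ref{lem:Q8}, each has multiplicity one.

\smallskip
\emph{Step 4: the triangle.} The slopes $(2,3),(1,1),(1,2)$ give an exact triangle relating $V$ to the two spaces from Step 3. These both have dimension four. By exactness, the map into $V$ and the map out of $V$ have the same rank $m$, and $\dim V=2m$.

At least one of these two maps is a counted map, and so is $\Gamma$-equivariant. Its image involves a single character by Step 2, and has no repeated character by Step 3. Hence $m\leq1$ and $\dim V\leq2$. By Step 2, $V=0$.
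\end{proof}

\subsection{Vanishing}

Let $(\mathrm V_g)$ be the following statement: $HSI(Y,c;k)=0$ whenever $Y$ contains a closed connected oriented surface $F$ of genus $g$ with $c\cdot F$ odd.

\begin{lemma}\label{lem:bundles}
Let $g\geq1$, and assume $(\mathrm V_{g-1})$. Then $\dim HSI(Y,c;k)$ is the same for all genus $g$ surface bundles $Y$ over the circle and all classes $c$ that are odd on the fiber.
\end{lemma}

\begin{proof}
Let $Y_\phi$ be the bundle with monodromy $\phi$, and $a$ a nonseparating curve in a fiber. Let $X$ be the exterior of $a$, with meridian $m$ and fiber framing $\ell$. Then $X(m)=Y_\phi$ and $X(m+\ell)=Y_{\phi'}$, where $\phi'$ differs from $\phi$ by a Dehn twist along $a$. Lift $c$ to $H_1(X;\ff)$.

Compressing the fiber along $a$ gives a surface of genus $g-1$ in $X(\ell)$. It is homologous to a parallel fiber, so both $c$ and $c+k_\ell$ are odd on it. Both of the corresponding Floer groups vanish, by $(\mathrm V_{g-1})$. We apply Theorem~\ref{thm:caz}(b) first with $\alpha=\ell$ and then with $\alpha=m$, and obtain
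$$HSI(Y_\phi,c;k)\cong HSI(Y_{\phi'},c;k)\cong HSI(Y_\phi,c+[a];k).$$
Dehn twists along nonseparating curves generate the mapping class group. Also, any two classes that are odd on the fiber differ by a sum of such curves. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:double}
Let $F$ have genus $g\geq1$. If $HSI(F\times S^1,c;k)=0$ for all $c$ that are odd on $F$, then $(\mathrm V_g)$ holds.
\end{lemma}

\begin{proof}
Suppose that $F\subset Y$ and that $c\cdot F$ is odd. Then $F$ is nonseparating, so there is a simple loop $\gamma$ meeting it once. Let $W$ be a regular neighborhood of $F\cup\gamma$, and $W'$ the closure of its complement. Both are connected, and so is $\partial W$. Since $c+[\gamma]$ is even on $F$, it comes from a class $c'\in H_1(W';\ff)$. Put the base point on $\partial W$, and set $\uL=\uL(W,[\gamma])$ and $\uL'=\uL(W',c')$. Then $HSI(Y,c)=HF(\uL,\uL')$.

The string $(\uL,\uL^t)$ describes the double of $W$, with twisting class the sum of $\gamma$ and its mirror image. Since $W$ is $F\times[0,1]$ with a one-handle attached, its double is $(F\times S^1)\#(S^1\times S^2)$. The twisting class is odd on $F$. By the hypothesis and the K\"unneth formula, $HF(\uL,\uL^t;k)=0$. Now apply Lemma~\ref{lem:unit}.
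\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}(a)]
We prove $(\mathrm V_g)$ by induction on $g$. If $g=0$, then $Y$ has a summand $S^1\times S^2$ on which the twisting class is nonzero. The Lagrangians for this summand are $\{B_1=I\}$ and $\{B_1=-I\}$, which are disjoint. So $(\mathrm V_0)$ follows from the K\"unneth formula.

For $g\geq1$, Lemmas~\ref{lem:bundles} and \ref{lem:double} reduce us to finding one genus $g$ bundle, with one class odd on the fiber, whose Floer homology is zero. When $g=1$, this is Proposition~\ref{prop:torus}. When $g\geq2$, choose curves $a,b\subset F$ meeting once. Take $F\times S^1$ with $c=[\mathrm{pt}\times S^1]+[b]$. This class is odd on the fiber and on the torus $a\times S^1$, so $(\mathrm V_1)$ applies.

A disconnected surface on which $c$ is odd has a component on which $c$ is odd. So $HSI(Y,c;k)=0$ in all cases, for every $k$ of characteristic other than $2$. Since $HSI(Y,c)$ is finitely generated, it is a finite $2$-group.
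\end{proof}

\subsection{Surgery}

Let $K\subset Y$ be a null-homologous knot, and write $Y_n$ for $n$-surgery on $K$. Every class in $H_1(Y;\ff)$ or $H_1(Y_{\pm1};\ff)$ lifts to a class $c$ on the exterior that is even on a Seifert surface, because we are free to add the meridian. In $Y_0$, the sum of $c$ and the core is odd on the capped Seifert surface. Theorem~\ref{thm:odd}(a) and the exact triangle give a relatively graded isomorphism
\begin{equation}\label{eq:pm1}
HSI(Y,c)\otimes\zh\cong HSI(Y_{\pm1},c)\otimes\zh.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:odd}(c)]
Suppose that an isomorphism between the first homology groups of two closed three-manifolds preserves the linking forms and all the triple cup product forms. By \cite[Theorem 3.1]{CGO}, the manifolds are related by a sequence of $\pm1$-surgeries on null-homologous knots. Apply \eqref{eq:pm1} with $c=0$.
\end{proof}

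\begin{proof}[Proof of Theorem~\ref{thm:odd}(b)]
Set $d(Y)=\max_c\dim HSI(Y,c;k)$. For a null-homologous knot, \eqref{eq:pm1} gives $d(Y_{\pm1})=d(Y)$. The triangle for the slopes $\infty,n,n+1$ gives $d(Y_{n+1})\leq d(Y_n)+d(Y)$, and similarly with $n$ and $n+1$ interchanged. Hence
$$d(Y_n)\leq|n|\,d(Y)\qquad(n\neq0).$$

Suppose that $Y'$ is obtained by surgery with nonzero integer framings on a link in $S^3$ whose pairwise linking numbers vanish. Each component is null-homologous after surgery on the preceding ones, and its Seifert framing is unchanged. Starting from $d(S^3)=1$, we get $d(Y')\leq|H_1(Y';\zz)|$.

By Ohtsuki's diagonalization lemma \cite{Ohtsuki}, any rational homology sphere $Y$ becomes such a $Y'$ after taking the connected sum with suitable lens spaces. The Euler characteristic bounds the dimension for each summand from below by the order of its first homology. The K\"unneth formula now forces $\dim HSI(Y,c;k)=|H_1(Y;\zz)|$. This holds for $k=\qq$ and for every field of odd prime order, so there is no odd torsion.
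\end{proof}

\section{Coefficients modulo two}

In this section all Floer groups have coefficients in $\ff$.

\subsection{Moving a handlebody across the correspondence}

Let $L\subset G^{2h}$ be a handlebody Lagrangian. Boundary connected sum with the handlebody gives a cobordism from a surface of genus $n$ to one of genus $n+h$. Let $J_L$ be its string from $\nn_n$ to $\nn_{n+h}$. It consists of $h$ one-handle correspondences, each the closure of
$$e=\{(z,(z,A,I))\mid A\in G\},$$
followed by the graph of a diffeomorphism supported on the last $h$ handles.

The same formulas define correspondences between the spaces $\mm_b$, such as $\bar e=\{([y],[y,A,I])\}$. Their successive compositions are embedded and simply connected. The result is
$$\bar J_L=\{([y],[y,l])\mid y\in Z_b,\ l\in L\}\subset\mm_b^-\times\mm_{b+h}.$$

\begin{lemma}\label{lem:slide}
For $b\geq2$, we have
$$(C_b,J_L)\sim(\id\times\bar J_L,\,C_{b+h}),\qquad (C_{b+h},J_L^t)\sim(\id\times\bar J_L^t,\,C_b).$$
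\end{lemma}

\begin{proof}
It suffices to treat the elementary pieces. For the graph of a diffeomorphism the claim is immediate. For a one-handle, we have
\begin{align*}
C_b\circ e&=\{([x],[y];(x,y,A,I))\}=(\id\times\bar e)\circ C_{b+1},\\
C_{b+1}\circ e^t&=\{([x],[y,A,I];(x,y))\}=(\id\times\bar e^t)\circ C_b,
\end{align*}
where $x\in Z_2$, $y\in Z_b$ and $A\in G$.

In three of these four compositions, the second correspondence submerses onto the middle manifold, and its output determines its input. So these three are embedded.

The remaining one is $C_{b+1}\circ e^t$. Here transversality means that $Z_{b+1}$ is transverse to $\{B_{b+1}=I\}$. This holds because $-I$ is a regular value of $\mu$ on $G^{2b}$. Since $SO(3)$ acts freely on $Z_b$, the element $A$ depends smoothly on the pair $([y,A,I],y)$. So this composition is embedded too.

Both composites are diffeomorphic to $Z_2\times Z_b\times G$, and hence are simply connected. They are disjoint from the hypersurfaces, as are $C_b$ and $C_{b+1}$. By the remark after Theorem~\ref{thm:compose}, the conditions on disks and cylinders hold.
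\end{proof}

\subsection{Proof of the comparison}

Consider the Lagrangians
\begin{align*}
S&=\{[y,A,I]\mid y\in Z_1,\ A\in G\}=\{B_2=I\}\subset\mm_2,\\
K&=\{A_2=A_4=I,\ A_3=B_1,\ B_3=A_1\}\subset\nn_4.
\end{align*}
The first is a three-sphere. The second comes from a handlebody $H_K$, namely the product of a punctured torus and an interval, with two one-handles added. Define a string from a point to a point by
$$\underline E=(S\times S,\ C_2,\ K^t).$$

Its generalized intersection points are the points of $K$ with $B_2=B_4=I$ and $[A_1,B_1]=-I$. They form a copy of $Z_1\cong SO(3)$. The linearized equations cut out the tangent space to $Z_1$, so the intersection is clean. By Lemma~\ref{lem:P}(c), $P(\underline E)$ is not a zero divisor.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Choose a Heegaard splitting of $Y$ of genus $h\geq1$, with Lagrangians $L_0$ and $L_1$. We simplify the string
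$$\uL=(S\times S,\ C_2,\ J_{L_0},\ J_{L_1}^t,\ K^t)$$
in two ways.

First, $(J_{L_0},J_{L_1}^t,K^t)$ and $(K^t,L_0,L_1^t)$ come from two decompositions of the same cobordism $H_K\#Y$. They are therefore equivalent, as recalled in Section~\ref{sec:twisted}. This gives
\begin{equation}\label{eq:first}
\uL\sim(\underline E,\ L_0,\ L_1^t).
\end{equation}

Second, Lemma~\ref{lem:slide} gives
$$\uL\sim(S\times S,\ \id\times\bar J_{L_0},\ \id\times\bar J_{L_1}^t,\ C_2,\ K^t).$$
The first three correspondences now involve only monotone manifolds with $R=\emptyset$. Let $e'$ be the one-handle correspondence from $\mm_{1+h}$ to $\mm_{2+h}$ that inserts $(A,I)$ as the second pair of coordinates. Then $S\times e'$ goes from $\mm_{1+h}$ to $\mm_2\times\mm_{2+h}$, and
$$(S\times S)\circ(\id\times\bar J_{L_0})=S\times\{[y,A,I,l]\mid y\in Z_1,\ A\in G,\ l\in L_0\}=\bar L_0\circ(S\times e').$$
Both compositions are embedded, because the second correspondence submerses onto the middle manifold and its output determines its input. We also have
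$$(S\times e')\circ(\id\times\bar J_{L_1}^t)=\bar L_1\times(S\times S).$$
Indeed, the fiber product is the product of $S$ with the set of points $[y,A,I,l]$, where $y\in Z_1$, $A\in G$ and $l\in L_1$. It is cut out transversely, because the commutator map is a submersion at $y$. We can fix $y=(\mathbf i,\mathbf j)$, and this uses up the conjugation action. The projection is then the identity map of $L_1\times G\times G$. So this composition is embedded as well.

All these Lagrangians are simply connected. Hence
\begin{equation}\label{eq:second}
\uL\sim(\bar L_0,\ \bar L_1^t,\ \underline E).
\end{equation}

By \eqref{eq:first}, \eqref{eq:second} and Lemma~\ref{lem:P},
$$P(\underline E)\,P(L_0,L_1^t)\doteq P(\underline E)\,P(\bar L_0,\bar L_1^t).$$
Cancel $P(\underline E)$ and set $s=1$. We find that $HSI(Y;\ff)$ and $SI^\#(Y;\ff)$ have the same Poincar\'e polynomial, up to a shift in $\zz/4\zz$. Finally, $SI^\#(Y)\cong I^\#(Y)$ as relatively $\zz/4\zz$-graded groups by \cite[Theorem 3]{DFL}, and the universal coefficient theorem gives the same statement over $\ff$.
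\end{proof}

\section{Properties and examples}

\subsection{Donaldson's groups}

Let $Y$ be an integral homology sphere, and $(C,d)$ its instanton Floer complex over $\qq$. There are maps $U:C\to C$, $D_1:C\to\qq$ and $D_2:\qq\to C$ such that $D_1d=0$, $dD_2=0$, and $dU-Ud$ is a nonzero multiple of $D_2D_1$. With suitable normalizations, $\widetilde{HF}(Y)$ is the homology of $C\oplus C\oplus\qq$ with the differential
$$(a,b,\lambda)\mapsto(da,\ Ua-db+D_2\lambda,\ D_1a).$$

Fr{\o}yshov's reduced group is the quotient of $\bigcap_n\ker(D_1U^n)\subset H(C)$ by the span of the classes $[U^nD_2(1)]$. A nonzero multiple of $U$ induces an endomorphism $u$ of this group. Fr{\o}yshov \cite{Froyshov} proved that $u^2-64$ is nilpotent. In particular, $u$ is invertible.

The following consequence is presumably known to experts; Scaduto \cite{Scaduto} makes a similar calculation for $I^\#$.

\begin{proposition}\label{prop:tilde}
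We have $\dim\widetilde{HF}(Y)=1$.
\end{proposition}

\begin{proof}
Apply the relation for $dU-Ud$ to a cycle. It shows that either $D_1$ vanishes on all cycles, or $D_2(1)$ is a boundary. Reversing the orientation of $Y$ dualizes the complex and exchanges the two cases. So we may assume that we are in the first case, and write $D_1=\varphi d$.

Replacing $\lambda$ by $\lambda-\varphi(a)$ identifies the complex with the cone of the chain map
$$(U',D_2):C\oplus\qq\to C,\qquad U'=U+D_2\varphi.$$
Let $B\subset H(C)$ be the smallest $U'$-invariant subspace containing $[D_2(1)]$. The reduced group is $H(C)/B$, and $U'$ induces a nonzero multiple of $u$ on it. The image of $(U',D_2)$ in homology contains $B$. It also surjects onto $H(C)/B$, since $u$ is invertible. So $(U',D_2)$ is onto in homology, and its kernel has dimension one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
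Combine Theorem~\ref{thm:odd}(b) with Proposition~\ref{prop:tilde}. Any two one-dimensional relatively graded vector spaces are isomorphic.
\end{proof}

\subsection{Examples}

Theorems~\ref{thm:two} and \ref{thm:odd}, together with the universal coefficient theorem, give the following description.

\begin{corollary}
If $b_1(Y)=0$ and $n=|H_1(Y;\zz)|$, then $HSI(Y)\cong\zz^n\oplus T$, where $T$ is a direct sum of exactly
$$\tfrac12\bigl(\dim I^\#(Y;\ff)-n\bigr)$$
nontrivial cyclic $2$-groups.
\end{corollary}

For the Brieskorn sphere $\Sigma(2,3,7)$, both $\widehat{HF}$ and $I^\#$ have rank three \cite{OS,Scaduto}. On the other hand, $HSI$ has rank one and nontrivial torsion. Thus the answer to \cite[Question 7.5]{MW} is negative, and $HSI\otimes\qq$ differs from $SI^\#\otimes\qq$.

For another example, suppose that $H_1(Y;\zz)\cong\zz^b$ and that the triple cup product vanishes; the second condition is automatic if $b\leq2$. Comparing $Y$ with $\#^b(S^1\times S^2)$ by Theorem~\ref{thm:odd}(c), we obtain
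$$HSI(Y)\otimes\zh\cong H_*(S^3;\zh)^{\otimes b}.$$

\subsection{Comparison with other approaches}\label{sec:comparisons}

Donaldson's group has a version $\widetilde I(Y;\zz)$ with integer coefficients, defined from the $SO(3)$-framed configuration space. Daemi, Miller Eismeier and Scaduto have announced that $\widetilde I(Y;\ff)\cong I^\#(Y;\ff)$ for rational homology spheres; see \cite[Section 2.3]{GM}. We have not used this result. Granting it, Theorem~\ref{thm:two} says that $HSI$ and $\widetilde I$ agree modulo $2$, just as Corollary~\ref{cor:conj} says that they agree rationally for integral homology spheres. The natural common refinement remains open:

\begin{question}
For an integral homology sphere $Y$, are $HSI(Y)$ and $\widetilde I(Y;\zz)$ isomorphic as relatively $\zz/8\zz$-graded abelian groups?
\end{question}

Our arguments do not determine the orders of the cyclic summands of $T$, and they compare the gradings only modulo $4$. Also, when $b_1(Y)>0$, Theorem~\ref{thm:odd}(c) does not give a closed formula. By analogy with $HF^\infty$, one might expect $HSI(Y)\otimes\qq$ to be computed by contraction with the triple cup product on $\Lambda^*H^1(Y;\qq)$, with one copy for each torsion element of $H_1(Y;\zz)$.

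\end{document}
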